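\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thm*}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}

\title[The integral crepant resolution conjecture]{The integral crepant resolution conjecture\\ for projective Gorenstein orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

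\begin{abstract}
Let $\cX$ be a projective Gorenstein orbifold and $Y$ a projective crepant resolution of its coarse space. We prove that their big quantum connections are related by analytic continuation in the exceptional parameters, and that the continuation matches their $\widehat\Gamma$-integral structures. The resulting isometry of $K$-groups is a Fourier--Mukai transformation. This is Iritani's integral form of the crepant resolution conjecture. We assume no torus action, semisimplicity, hard Lefschetz condition or convergence. The result also applies to $[\C^n/G]$ for every finite $G\subset SL_n(\C)$ which admits a projective crepant resolution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the transformation relating the Gromov--Witten theory of an orbifold to that of a crepant resolution. We show that it is defined over the integers.

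\subsection{Basic set-up}
An \emph{orbifold} is a connected smooth proper Deligne--Mumford quotient stack $X$ with projective coarse space. Let $H(X)=\bigoplus_pH^p(X)$ be the even cohomology of the inertia stack $IX$, with the Chen--Ruan grading. Let $K(X)$ be the topological $K$-group modulo torsion, with Euler form $\chi(v,w)=\chi(v^\vee\otimes w)$.

Fix a morphism $X\to Z$ to a projective variety or stack. We write $P^\beta$ for the Novikov monomial of the image in $Z$ of a curve class $\beta$. Curves contracted in $Z$ are thus weighted only through the divisor equation. For $\tau\in H(X)$ let $\star_\tau$ be the quantum product, and put
\[
M(\tau,z)\alpha=\alpha+\sum_{\beta,m,i}\frac{P^\beta}{m!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\phi_i}{-z-\psi}\Big\rangle_{0,m+2,\beta}\phi^i .
\]
Let $L$ be the adjoint of $M$, so that $L(\tau,z)^{-1}=M(\tau,-z)$. Following Iritani \cite{I1}, a class $v\in K(X)$ defines
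\[
\fs_X(v)=L\,z^{-\mu}z^{c_1}\Psi_X(v),\qquad
\Psi_X(v)=(2\pi)^{-n/2}\,\widehat\Gamma_X\cup(2\pi i)^{\deg_0/2}\operatorname{inv}^*\widetilde{\ch}(v).
\]
Here $n=\dim X$, $\mu=(p-n)/2$ on $H^p$, and $\deg_0$ is the unshifted degree. With the Euler field $\sE=c_1+\sum_p(1-p/2)\tau_p$, we have
\begin{equation}\label{eq:flat}
\begin{gathered}
z\partial_\alpha\fs=-\alpha\star_\tau\fs,\qquad z^2\partial_z\fs=(\sE\star_\tau-z\mu)\fs,\\
\big(\fs(v)(e^{-\pi i}z),\fs(w)(z)\big)=\chi(v,w).
\end{gathered}
\end{equation}
The lattice $\fs_X(K(X))$ is the \emph{$\widehat\Gamma$-integral structure}.

We expand all series at $\tau+\xi$, where $\tau$ is an analytic variable and $\xi\in H(X)$ is a formal one. A series \emph{converges} on a domain if all its coefficients with respect to $(P,\xi)$ converge there. Analytic continuation, asymptotic expansions and polynomiality are also understood coefficientwise. Translating $\tau$ by a divisor class from $Z$ only rescales $P$, so domains are taken invariant under such translations.

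\subsection{Results}
The crepant resolution conjecture \cite{Ru,BG,CIT,CR} predicts that an orbifold and a crepant resolution have the same Gromov--Witten theory, up to analytic continuation and a symplectic transformation. Iritani \cite{I1,I2} predicted what this transformation is. It should preserve the integral structures, which were also found in \cite{KKP}, and should come from a Fourier--Mukai transformation.

\begin{thm*}[=Theorem \ref{thm:main}]
Let $\cX$ be an orbifold whose stabilizers act on the tangent spaces faithfully and with determinant one. Let $Z$ be its coarse space and $Y\to Z$ a projective crepant resolution. Fix ample classes on $\cX$ and $Y$.
\begin{enumerate}
\item For $X=\cX,Y$, with ample class $\omega$, the quantum product converges at $\tau=\omega\log Q+a$ for all small $Q$ and $a\in H^2(X)$.
\item The quantum product of $Y$ continues analytically along a path in $H^2(Y)$. Near the end of the path,
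\begin{equation}\label{eq:main}
\fs_Y(\Phi v)(\tau,z)=R(\tau,z)\,\fs_\cX(v)(f(\tau),z)\qquad\text{for all }v\in K(\cX).
\end{equation}
Here $f$ is an invertible change of variables onto a neighbourhood of a point as in (1), and $R$, $R^{-1}$ are polynomial in $z$.
\item The map $\Phi\colon K(\cX)\to K(Y)$ is the Fourier--Mukai transformation of a coherent complex on $\cX\times_ZY$. It is an isomorphism of lattices and preserves the Euler form.
\end{enumerate}
\end{thm*}

Equation \eqref{eq:main} can be written as
\begin{equation}\label{eq:U}
L_Y(\tau)\,\mathbb U=R\,L_\cX(f(\tau)),\qquad \mathbb U=z^{-\mu}\Psi_Y\Phi\Psi_\cX^{-1}z^{\mu}.
\end{equation}
So $\mathbb U(-z)$ is the symplectic transformation which identifies the Givental cones. Corollary \ref{cor:local} gives the local version for $[\C^n/G]$.

The integral conjecture was proved for toric orbifolds and complete intersections in them by Coates--Iritani--Jiang \cite{CIJ}, following \cite{BH,I1}. It was proved for $\mathrm{Hilb}^n(\C^2)$ by Pandharipande--Tseng \cite{PT}, and recently for type $D$ surface singularities by Brini--Ma \cite{BM}. In higher genus, Genlik--Tseng \cite{GT} treat $[\C^n/\mathbb Z_n]$, and \cite{TR} treats toric Calabi--Yau $3$-orbifolds. All these proofs rest on explicit solutions of the quantum differential equation. In \cite{GT}, for example, the constants of integration are matched by Stirling's formula for a product of Gamma functions. Such products appear here too, but only as normal contributions on a master space.

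Our theorem concerns the non-equivariant theory in genus zero; see \cite{CI} for the passage to higher genus in the semisimple case. The variables $P$ remain formal. We do not prove that the Fourier--Mukai functor is a derived equivalence.

The proof is an induction on stabilizers. Blowing up a deepest stratum of $\cX$ gives an orbifold $\cX'$ with a crepant partner $Y'$, and $Y$ is reached from $Y'$ by flips and blow-downs. For $[\C^n/\mathbb Z_n]$, both $\cX'$ and $Y'$ are the $n$-th root stack of $K\mathbb P^{n-1}$ along the zero section. By induction $\cX'$ and $Y'$ have the same quantum connection, which is irregular at $z=0$. The connections of $\cX$ and $Y$ appear as one graded piece of it, at two ends of the parameter space. At both ends the corresponding Stokes subspace is a grade restriction window. In between it is mutated through the other Stokes subspaces. Those are integral because the centre of the blow-up is a gerbe.

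Several ingredients come from earlier work. The Fourier transform on a master space is Iritani's method for blow-ups of manifolds \cite{I5}; see also \cite{GYY,Go}. Pole cancellation by shift operators follows \cite{AO,I3}. The relation between windows and Mellin--Barnes contours is from \cite{HR,CIJ}. Stokes structures were compared with semiorthogonal decompositions in \cite{GGI,SS}, for toric blow-ups in \cite{I4}, and for standard flips in \cite{ShSh}.

\subsection{Outline}
Section \ref{sec:base} sets up the theory over a base and constructs $\cX'$ and $Y'$. Section \ref{sec:master} studies the master space of a wall. Section \ref{sec:comparison} proves the Main Theorem, using one asymptotic statement, Proposition \ref{prop:asym}. That statement is proved in Section \ref{sec:MB}. Appendix \ref{app} contains the facts about Stokes subspaces that we use.

\subsection{Notation}
The coefficient of the unit in $\tau$ is $\tau^0$. An \emph{eigenvalue} means an eigenvalue of $\sE\star_\tau$ at $P=\xi=0$. A sector in the $z$-plane is \emph{wide} if its opening exceeds $\pi$. We put
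\[
\gamma(s)=(2\pi)^{-1/2}z^{s-1/2}\Gamma(s),\qquad\text{so that}\quad\gamma(s+1)=zs\,\gamma(s).
\]
Products over a vector bundle run over its Chern roots $x$ on each component of the inertia stack. The corresponding age is $a\in[0,1)$, and $\bar a\in(0,1]$ is congruent to $a$ modulo $1$. We put $\ch_z=\sum e^{2\pi i(a+x/z)}$.

\section{Orbifold Gromov--Witten theory over a base}\label{sec:base}

\subsection{Flat sections}
The induction requires $Z$ to be a stack. A \emph{base} is a proper normal Gorenstein Deligne--Mumford stack with projective coarse space and trivial generic stabilizer, whose stabilizers act faithfully on a direct sum of line bundles.

For $X\to Z$, the group $\operatorname{Pic}Z$ acts on $H(X)$ by the factors $e^{2\pi ia}$. Let $H_Z(X)$ be the fixed subspace. It is spanned by the sectors that are untwisted in $Z$, and it is all of $H(X)$ if $Z$ is a variety. Invariants of contracted curves are preserved by this action. Hence every map below that is canonically determined by them preserves $H_Z$ at $P=0$. Analytic variables always lie in $H_Z$.

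Give $z$ weight $1$, a Novikov monomial weight $c_1\cdot\beta$, and the coordinates on $H^p$ weight $1-p/2$. The dimension axiom says that $L$ is homogeneous. Equivalently, the \emph{Euler flow} $\tau\mapsto c_1\log t+\sum_p t^{1-p/2}\tau_p$, together with $z\mapsto tz$, multiplies $\fs(v)$ by $t^{-\mu}$. Writing out the definition of $\Psi_X$ gives
\begin{equation}\label{eq:charge}
(\alpha,\fs_X(v))=\int_{IX}M\alpha\cdot\ch_z(v)\prod_{TX}\gamma(\bar a+x/z).
\end{equation}

Suppose $X\to Z$ is birational and $p\in X$ is a general point. No contracted curve passes through $p$. So at $P=\xi=0$,
\begin{equation}\label{eq:point}
\fs([\mathcal O_p])=\text{const}\cdot e^{-\tau^0/z}z^{-n/2}[p].
\end{equation}
In particular $\tau^0$ is an eigenvalue.

\subsection{Fourier--Mukai operators}\label{sec:FM}
An \emph{FM operator} $K(X_1)\to K(X_2)$ is the map defined by a class of coherent sheaves on $X_1\times_ZX_2$. FM operators are closed under sums and composition. By Grothendieck duality they are closed under both adjoints for $\chi$; we write $\chi(jv,w)=\chi(v,j^\dagger w)$. They commute with line bundles from $Z$. If $X_1$ and $X_2$ are birational to $Z$, they send $[\mathcal O_p]$ to a multiple of $[\mathcal O_p]$.

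A subspace $U\subset K(X)_\C$ is \emph{admissible} if $\chi$ is nondegenerate on $U$ and the projection $p_U$ onto $U$ along $\{w:\chi(U,w)=0\}$ is an FM operator. The projection along the other orthogonal of $U$ is an adjoint of $p_U$, so it is an FM operator too. We use two rules.
\begin{itemize}
\item If $U,U'$ are admissible and $\chi(U',U)=0$, then $U+U'$ is admissible. Indeed, $1-p_{U+U'}=(1-p_U)(1-p_{U'})$.
\item If an FM operator $j$ is isometric on an admissible $U$, then $jU$ is admissible. Indeed, $p_{jU}=jp_Uj^\dagger$.
\end{itemize}

\subsection{Crepant pairs}
A \emph{crepant pair} over a base $Z$ consists of orbifolds $\cX\to Z\leftarrow Y$ of the following kind. \'Etale locally on $Z$, the map $\cX\to Z$ is the coarse space map of a smooth stack whose stabilizers act on tangent spaces faithfully and with determinant one. The map $Y\to Z$ is a representable projective crepant resolution.

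For $X=\cX,Y$ we have $H^{<2}_Z(X)=H^0(X)$, and contracted curves have weight zero. Homogeneity therefore gives:
\begin{itemize}
\item[$(*)$] $e^{\tau^0/z}L$ is polynomial in $z^{-1}$ and in the coordinates on $H_Z^{>2}$, and $\tau^0$ is the only eigenvalue.
\end{itemize}

Assume $\cX\ne Z$. Let $\cS$ be a connected component of the locus where the relative stabilizer of $\cX\to Z$ has the largest order. It is smooth of codimension $r\ge2$, and is a gerbe over its image in $Z$. On any quotient by $\C^*$, let $\Lambda$ be the line bundle of the standard character.

\begin{prop}\label{prop:geom}
There are a stack $D_Z$ affine over $Z$ and smooth stacks $D_\cX\to D_Z\leftarrow D_Y$, all with $\C^*$-actions, with the following properties.
\begin{enumerate}
\item For $X=\cX,Y,Z$, the GIT quotient of $D_X$ in one extreme chamber is $X$, and $\Lambda$ is trivial on it. Let $X'$ be the quotient in the other extreme chamber.
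\item The pair $(\cX',Y')$ is a crepant pair over the base $Z'$, and $\Lambda$ is ample on $Z'$ over $Z$. The stack $\cX'$ is the blow-up of $\cX$ along $\cS$. Its relative stabilizers over the image of $\cS$ have smaller order than those of $\cS$.
\item For $X=\cX,Y$ we have $c_1([D_X/\C^*])=c_1(Z)+(r-1)c_1(\Lambda)$. Every ample class on $X$ extends to an equivariant class on $D_X$ which is ample over $D_Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I$ be the ideal of $\cS$ and let $D_\cX=\operatorname{Spec}\bigoplus_{k\in\mathbb Z}I^kh^{-k}$ be the deformation to the normal cone. Let $D_Z$ be its coarse space relative to $Z$. In a linearizing chart at a point of $\cS$ with relative stabilizer $G$,
\[
D_\cX=[(\C^{n-r}\times\C^r\times\C_h)/G],
\]
where $G$ acts on $\C^r$ without invariants and $\C^*$ acts with weights $(0,1,-1)$. The map to $\cX$ is $(e,v,h)\mapsto(e,hv)$.

Since $Z$ is $\mathbb Q$-factorial, an ample class on $Y$ is $-\sum d_iE_i$ plus a class from $Z$, where the $E_i$ are the exceptional divisors. Then $Y$ is the Proj of the algebra $\bigoplus_k\{\operatorname{ord}_{E_i}\ge kd_i\text{ for all }i\}$. Define $D_Y\to D_Z$ by the same formula, using the divisors $E_i\times\C^*$ over $\{h\neq0\}$.

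In the chart, crepant valuations are the monomial valuations attached to elements of $G$ of age one \cite{IR}. They are invariant under translations of $\C^{n-r}$ and under scaling of $\C^r$. So $Y$ is locally $\C^{n-r}\times Y_G$, for a $\C^*$-equivariant crepant resolution $Y_G$ of $\C^r/G$, and $D_Y$ is locally $\C^{n-r}\times Y_G\times\C_h$. Thus $D_Y\to D_Z$ is a projective crepant resolution, and (3) follows.

The semistable loci in the extreme chambers are the preimages of $\{h\ne0\}$ and of $\{v\ne0\}$. This gives (1) and (2), because the stabilizer in $G$ of a vector $v\neq0$ is a proper subgroup, and $Z'\to Z\times B\C^*$ is representable.
\end{proof}

\section{Gromov--Witten theory of the master space}\label{sec:master}

\subsection{The master space}
Fix a wall for the GIT quotients of $D_\cX$ or $D_Y$. Let $U$ be its semistable locus, $\fW=[U/\C^*]$, and let $\omega_0$ be an ample rational class on the projective quotient of $U$. Perturbing the linearization by $\pm\Lambda$ gives orbifolds $X_\pm\subset\fW$, which are birational to $Z$.

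Choose $m$ such that all finite stabilizers of $\fW$ act trivially on $\Lambda^m$. Let $W\subset\mathbb P(\mathcal O\oplus\Lambda^m)$ be Thaddeus's master space \cite{Th}. It is the orbifold obtained from $[U/\mu_m]$ by adding $X_+$ in one section and $X_-$ in the other. The torus $T=\C^*/\mu_m$ acts on it, with equivariant parameter $\lambda$. The following facts are immediate.
\begin{enumerate}
\item[(W1)] The fixed locus is $X_+\sqcup F\sqcup X_-$. The divisor $X_\pm$ has normal Chern root $x=\rho_\pm\mp\lambda$, with age zero on every sector. At each component of $F$ the normal weights $w_j$ are rational, with sum $c=(r-1)/m>0$.
\item[(W2)] The stabilizer in $[W/T]$ of a non-fixed point maps trivially to $T$. So $T$ acts freely on the coarse space away from the fixed locus.
\item[(W3)] The class $\Omega=\omega_0+\epsilon([X_+]+[X_-])$ is ample for small rational $\epsilon>0$, and
\[
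c_1(W)=c_1(Z)+c([X_+]-[X_-])+[X_+]+[X_-].
\]
\end{enumerate}
Let $\kappa_\pm\colon H_T(W)\to H(X_\pm)$ be restriction followed by setting $x=0$. These maps preserve degrees. They are surjective, because $IX_\pm$ consists of extremal fixed components of $IW$. Let $\sH\subset H_T(W)$ be the space of classes of degree at most a large constant. We form the equivariant operator $M_W$ with formal parameter $\tau\in\sH$ and Novikov monomials $P^\beta Q^{\Omega\cdot\beta}$. The \emph{origin} is the point $Q=P=\tau=0$.

For a fixed component $C$, a class $\alpha\in\sH$ and a topological $K$-class $E$ on $\fW$, put
\begin{align*}
f^\alpha_C&=Q^{-\epsilon([X_+]+[X_-])/z}\,(M_W\alpha)|_{IC}\prod_{N_C}\gamma(a+x/z),\\
\varphi^\alpha_C(E)&=\int_{IC}f_C^\alpha\,\ch_z(E)\prod_{TC}\gamma(\bar a+x/z).
\end{align*}
We regard these as functions of $s=\lambda/z$.

\subsection{Cancellation of poles}

\begin{lem}\label{lem:poles}\hfill
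\begin{enumerate}
\item The poles of $\varphi_C^\alpha(E)$ lie at integers, and they cancel in $\sum_C\varphi^\alpha_C(E)$.
\item The contribution of a curve class $\beta$ to $(M_W\alpha)|_{IX_\pm}$ is a rational function of the normal root $x$. Its poles are simple and lie at $x=kz$ with $0<k\le\Omega\cdot\beta/\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
A pole of $(M_W\alpha)|_{IC}$ comes from a fixed stable map whose last marking lies on a cover of an orbit. Let $k$ be the degree of the cover on coarse spaces. By (W2), $\psi$ has weight $\pm\lambda/k$, so $s=\pm k$. For $C=X_\pm$ the pole is at $x=kz$, and $\Omega\cdot\beta\ge k\epsilon$ because $\Omega$ has degree at least $\epsilon$ on the orbit. A factor $\gamma(a+x/z)$ of weight $w$ has a pole only if $a+ws\in\mathbb Z$. Then an element of the stabilizer lying over $e^{2\pi is}\in T$ fixes a normal vector, so $s\in\mathbb Z$ by (W2).

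Since $\gamma(1+x/z)=x\gamma(x/z)$, the sum $\sum_C\varphi_C^\alpha(E)$ is the localization formula for an integral over $IW$ of a class regular at $s=0$. So the poles cancel at $s=0$.

We move an integer $d$ to $0$ with the shift operator. Take the Seidel space of the cocharacter $d$. It is a $W$-bundle over $\mathbb P^1$ with an action of $T\times\C^*$, and its fibres over $0$ and $\infty$ have parameters $\lambda$ and $\lambda-dz$. Count genus zero maps in section classes, with $\alpha$ inserted over $0$, an output over $\infty$, and bulk class $\tau$. By properness this defines a series $\alpha_d$ with coefficients in $H_T(W)[z]$.

We compute it by virtual localization, as in \cite[Theorem 3.14]{I3}. A fixed map consists of a constant section in some $C$, with stable maps attached over $0$ and $\infty$. The latter contribute $M_W(\lambda,z)$ and $M_W(\lambda-dz,-z)$. The only change for orbifolds is that the section is twisted at $0$ and $\infty$. Such sections are parametrized by $IC$, through evaluation at either end.

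Consider an equivariant line bundle along such a section. Let $(a,x)$ be its age and root at $0$, and $(a',x')$ those in the output sector at $\infty$. Then
\begin{equation}\label{eq:integer}
(a+x/z)-(a'+x'/z)\in\mathbb Z .
\end{equation}
Its sections have weights $x+az,\ x+(a+1)z,\dots,\ x'+(\bar a'-1)z$. So the Euler class of its cohomology is $\gamma(\bar a'+x'/z)/\gamma(a+x/z)$, and this formula also holds in negative degree. The degree of the section accounts for the power of $Q$ in $f_C$. Using the unitarity of $M_W$, we obtain
\[
f_C^\alpha(\lambda)=f_C^{\alpha_d}(\lambda-dz),
\]
where the sectors on the two sides correspond through the two evaluations. By \eqref{eq:integer}, $\ch_z(E)$ and the factors from $TC$ are unchanged under this correspondence. Hence $\varphi^\alpha_C(E)(s)=\varphi_C^{\alpha_d}(E)(s-d)$ for all $C$, which proves (1). Finally $M_W\alpha_d$ is regular at $s=0$. So $f^\alpha_{X_\pm}$ has at most simple poles in $x$, which proves (2).
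\end{proof}

\subsection{Fourier transforms}
We recall that Givental's cone $\mathcal L_C$ is ruled by the spaces $zM_C(\sigma)H(C)[z]$, suitably completed. Its tangent space along such a ruling is $M_C(\sigma)H(C)[z]$; see \cite{Gi,Ts}. Stirling's series is
\begin{equation}\label{eq:stirling}
\gamma(a+x/z)\sim x^{a-1/2}\exp\Big(\frac{x\log x-x}{z}+\sum_{k\ge2}\frac{(-1)^kB_k(a)}{k(k-1)}\frac{z^{k-1}}{x^{k-1}}\Big).
\end{equation}
Substitute it in $f_C^\alpha$, with any choice of logarithms, and multiply by any exponential of a scalar multiple of $\lambda/z$. For $C=X_\pm$, treat $y=Q^\epsilon$ in the prefactor as an independent variable. The result has the form $e^{\phi(\lambda)/z}g^\alpha(\lambda)$ with a scalar phase $\phi$. Let $\hat f^\alpha_C$ be the formal stationary phase expansion of
\[
\frac1{i\sqrt{2\pi z}}\int e^{\phi(\lambda)/z}g^\alpha(\lambda)\,d\lambda
\]
at a critical point $\lambda_0$. Apart from a prefactor, it is a series in $\lambda_0^{-1}$.

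\begin{lem}\label{lem:cone}
We have $\hat f^\alpha_C=M_C(\sigma_C)\Theta_C\alpha$, where $\sigma_C$ is independent of $\alpha$ and $\Theta_C$ contains no negative powers of $z$.
\end{lem}

\begin{proof}
In the localization formula for $(M_W1)|_{IC}$, single out the component carrying the last marking when it maps into $C$. All other contributions form a power series in $z$, which is the input of the theory of $C$ twisted by $1/e_T(N_C)$. So $-z(M_W1)|_{IC}$ lies on the twisted cone, as in \cite{Br,FL}. By the orbifold quantum Riemann--Roch theorem \cite{Ts}, \cite[Theorem 4.1]{CCIT}, multiplication by the series \eqref{eq:stirling} for $N_C$ carries the twisted cone to $\mathcal L_C$. By the string and divisor equations, $-zg^1(\lambda)$ lies on $\mathcal L_C$, with suitably rescaled Novikov variables.

Choose a coordinate $v$ with $\phi=\phi(\lambda_0)+v^2/2$. Then
\[
\hat f_C^\alpha=e^{\phi(\lambda_0)/z}\exp\big(-\tfrac z2\partial_v^2\big)\big(\lambda'(v)g^\alpha\big)\big|_{v=0}.
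\]
This converges in powers of $\lambda_0^{-1}$. For a family $h(v)$ on the cone, $\partial_vh$ is tangent to the cone, and $z\partial_v$ preserves the family of tangent spaces. So $h\mapsto z\partial_v^2h$ is a vector field on the space of such families, and its flow preserves that space. Thus $-z\hat f^1_C\in\mathcal L_C$. The vectors $\hat f^\alpha_C=-z\partial_\alpha\hat f^1_C$ are tangent to the cone at this point.
\end{proof}

For $X_\pm$ the Fourier transform is exact. Define
\[
I^\alpha_\pm=\sqrt{2\pi z}\sum_{k\in\mathbb Z}\Res_{x/z=k}f^\alpha_{X_\pm}\,d(x/z).
\]
Let $M_\pm$ and $\fs_\pm$ be the series of $X_\pm$ with Novikov monomials $P^\beta Q^{\omega_0\cdot\beta}$.

\begin{prop}\label{prop:fourier}
We have $I_\pm^\alpha=M_\pm(\sigma_\pm)\Theta_\pm\alpha$, where $\sigma_\pm$ and $\Theta_\pm$ are power series in $(Q,P,\tau)$. The coefficients of $\Theta_+$ are polynomials in $z$, and those of $\Theta_-$ are power series in $z$. At the origin:
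\begin{enumerate}
\item $\sigma_+\in H^{<2}_Z(X_+)$, and both $\Theta_+\alpha$ and $d\sigma_+(\alpha)$ equal $\kappa_+\alpha$ plus classes of lower degree;
\item $\sigma_-\in H^{>2}_Z(X_-)$, and both $\Theta_-\alpha|_{z=0}$ and $d\sigma_-(\alpha)$ equal $\kappa_-\alpha$ plus classes of higher degree.
\end{enumerate}
\end{prop}

\begin{proof}
Keep the full Novikov monomials $Q^\beta$ of $W$ for the moment. By Lemma \ref{lem:poles}(2),
\[
f^\alpha_{X_\pm}=y^{-x/z}\sum_{\beta,j}Q^\beta c_{\beta,j}\,\gamma(j+x/z).
\]
The $c_{\beta,j}$ do not depend on $x$. For each $\beta$ and each power of $\tau$ finitely many integers $j$ occur, and they satisfy
\begin{equation}\label{eq:support}
\Omega\cdot\beta+\epsilon j\ge0 .
\end{equation}
The Mellin inversion formula for $\Gamma$ gives
\[
\frac1{i\sqrt{2\pi z}}\int y^{-x/z}\gamma(j+x/z)\,dx=y^je^{-y/z}.
\]
So the sum of residues and the stationary phase expansion are both $e^{-y/z}\sum Q^\beta y^jc_{\beta,j}$, and Lemma \ref{lem:cone} applies to this series. The Novikov monomials of $X_\pm$ are $Q^\beta y^{-\rho_\pm\cdot\beta}$, which specialize to $Q^{\omega_0\cdot\beta}$.

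Put $q=Q^\epsilon/y$. By \eqref{eq:support}, all monomials have nonnegative exponents in $q$ and $y$. Since $\sigma_\pm$ and $\Theta_\pm$ are computed recursively in powers of $q$ and $\tau$, the same is true for them. At $q=y=\tau=0$ we have $I_\pm^\alpha=\kappa_\pm\alpha$.

It remains to set $q=1$. The monomial $Q^\beta y^j$ has weight $c_1(W)\cdot\beta+j$. Inequality \eqref{eq:support} holds for every ample class $\omega_0+\epsilon_+[X_+]+\epsilon_-[X_-]$, with $\epsilon_\pm j$ as its second term. Hence a bound on the exponent of $y$ bounds the three numbers $\omega_0\cdot\beta$, $X_\pm\cdot\beta+j$ and $X_\mp\cdot\beta$. They all vanish if that exponent is zero. By (W3), a monomial with given exponents of $y$ and $P$, and with exponent $k$ of $q$, therefore has weight $\pm ck+O(1)$. The weight is exactly $\pm ck$ if the given exponents are zero. By homogeneity, only finitely many $k$ contribute to each power of $z$. So we may set $q=1$, and the remaining assertions are the homogeneity of $\sigma_\pm$ and $\Theta_\pm$.
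\end{proof}

\section{Comparison of quantum connections}\label{sec:comparison}

\subsection{Crossing a wall}
We use the Stokes subspaces $V_u^\theta$ and the graded pieces $\ft_u$ of Appendix \ref{app}. For a component of $F$, let $K_k\subset K(F)$ be the summand given by equivariant classes of weight $k$. Let $\eta=\sum_{w_j<0}|w_j|$ on that component. The following result is proved in Section \ref{sec:MB}. Expansions are as $z\to0$, coefficientwise in $(Q,P,\tau)$.

\begin{prop}\label{prop:asym}
Let $\theta\in\mathbb R$ be generic.
\begin{enumerate}
\item There is an isometric FM operator $\sw\colon K(X_-)\to K(X_+)$, commuting with $\omega_0$, such that on a wide sector centred at $\theta$,
\[
\big(\Theta_+\alpha,\fs_+(\sw v)(\sigma_+)\big)\sim\big(\Theta_-\alpha,\fs_-(v)(\sigma_-)\big).
\]
\item There are isometric FM operators $\iota_k\colon K_k\to K(X_+)$ and numbers $u_k\neq0$ such that on the ray $\arg z=\arg u_k$,
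\[
\big(\Theta_+\alpha,\fs_+(\iota_kv)(\sigma_+)\big)\sim\big(\Theta_F\alpha,\fs_F(v)(\sigma_F)\big).
\]
Here $|u_k|$ is independent of $k$, and $\arg u_k=-2\pi(k+\eta/2)/c$. At the origin, $\Theta_F|_{z=0}$ is surjective and $\sigma_F-u_k$ is an untwisted class of positive degree.
\item At the origin the eigenvalues for $X_+$ are the $u_k$ and $0$. We have $V_0^\theta=\sw K(X_-)_\C$.
\end{enumerate}
\end{prop}

To cross several walls in succession, we keep track of convergence along certain submanifolds. Split $H_Z^2(X)=H^2_{\rm un}\oplus H^2_{\rm tw}$, according to whether $\Lambda$ has age zero on the sector or not. Put
\[
A(X)=H_Z^{<2}(X)\oplus H^2_{\rm un},\qquad B(X)=H^2_{\rm tw}\oplus H_Z^{>2}(X).
\]
A \emph{chart in the direction $\omega$} is a family
\[
\tau=\omega\log Q+a+g(Q,a),\qquad a\in A(X),\quad g\in B(X),\quad g(0,0)\in H^{>2},
\]
such that $g$ and the quantum product are convergent power series in $a$ and a root of $Q$. The class $\omega$ is either ample, or is the class $\omega_0$ of a wall for which $X=X_-$. In the second case each coefficient is a finite sum by the dimension axiom. Along a chart $L$ converges too, since it solves linear equations with a regular singularity at $Q=0$.

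Fix a generic $\theta$. Let $j\colon K(X_2)\to K(X_1)$ be an isometric FM operator. We call $(X_2,\tau_2)$ a \emph{summand} of $(X_1,\tau_1)$ via $j$ if two conditions hold.
\begin{itemize}
\item Every eigenvalue at $\tau_2$ has the same multiplicity at $\tau_1$.
\item There is a submersion $\sigma$ from the formal neighbourhood of $\tau_1$ to that of $\tau_2$ with $\fs_1(jv)=R\,\fs_2(v)(\sigma)$. Here $R$ has an asymptotic expansion in nonnegative powers of $z$ on a wide sector centred at $\theta$, and is injective at $z=0$.
\end{itemize}
This relation is transitive, and is preserved by the Euler flow with $t>0$.

\begin{prop}\label{prop:step}
Suppose $X_+$ has a chart in the direction $\omega_0+\delta c_1$, with $\delta>0$ rational. Then $X_-$ has a chart in the direction $\omega_0$. Up to the Euler flow, each point of it with $Q>0$ and $(Q,a)$ small is a summand via $\sw$ of a point of the chart of $X_+$.
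\end{prop}

\begin{proof}
Apply the Euler flow with $t=Q^{-\delta}$. It changes the direction to $\omega_0$, expands the coordinates on $H^{<2}$, and multiplies the components of $g$ in $H^{>2}$ by positive powers of $Q$. We get a family $\omega_0\log Q+a+g(Q,a)$ which converges near $Q=0$, $a=\sigma_+(0)$. At $Q=0$ the new function $g$ depends only on the component of $a$ in $H^2_{\rm un}$. It takes values in $H^2_{\rm tw}$ and vanishes when that component does.

Choose a graded subspace $\sH'\subset\sH$, stable under $\operatorname{Pic}Z$, on which $\kappa_+$ is bijective. By Proposition \ref{prop:fourier}, $\sigma_+$ and $\Theta_+$ are invertible on $\sH'$. Solve
\[
\sigma_+(Q,P,\tau)=a+g(Q,a)+\xi
\]
formally for $\tau\in\sH'$. Let $R$ be the adjoint of $\Theta_-(\Theta_+|_{\sH'})^{-1}$. Proposition \ref{prop:asym}(1) gives $\fs_+\circ\sw\sim R\,\fs_-(\sigma_-)$, and hence $\Theta_-=R^*\Theta_+$ on all of $\sH$. Since $\Theta_-|_{z=0}$ is surjective, $R|_{z=0}$ is injective.

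At the origin the connection of $X_-$ is regular singular, because all its nonzero parameters have weight at most zero. So Lemma \ref{lem:recognition} applies, by Proposition \ref{prop:asym}(3). It shows that $L_-(\sigma_-)$ converges in $(Q,a)$ and describes the graded piece of the eigenvalues near $0$. The series $\sigma_-$ converges too, as it is the coefficient of $z^{-1}$ in $L_-(\sigma_-)^{-1}1$. The factor $Q^{-\omega_0/z}$ can be restored on both sides, since $\sw$ commutes with $\omega_0$.

We check the rank conditions at the origin. Differentiating $I^1_\pm$ gives
\[
\Theta_\pm\alpha\equiv d\sigma_\pm(\alpha)\star\Theta_\pm1\pmod z,
\]
and $\Theta_\pm1$ is a unit. Hence $d\sigma_-$ factors through $d\sigma_+$ on all of $\sH$. It is surjective, so $\xi\mapsto\sigma_-$ is a submersion.

Next we claim that $a\mapsto\operatorname{pr}_A\sigma_-$ is a submersion onto $A(X_-)$. Lift a homogeneous element of $A(X_-)$ to a class $\alpha\in\sH$ of the same degree, supported on sectors where $\Lambda$ and the line bundles from $Z$ have age zero if the degree is $2$, and lying in $H_Z$ otherwise. If its degree is less than $2$, then $d\sigma_+(\alpha)\in H_Z^{<2}$ is tangent to our family. If its degree is $2$, add to $\alpha$ a lift of $dg(\kappa_+\alpha)$ of degree $2$, supported on sectors where $\Lambda$ has nonzero age. Then $d\sigma_+(\alpha)$ is again tangent to the family. In both cases $\operatorname{pr}_Ad\sigma_-(\alpha)$ is the given element plus terms of higher degree. This proves the claim.

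Restrict $a$ to a subspace on which this submersion is invertible, and use $\operatorname{pr}_A\sigma_-$ as the new coordinate. Since $\sigma_-(0)\in H^{>2}$, we obtain a chart for $X_-$. All Taylor coefficients transverse to it converge, because $\xi\mapsto\sigma_-$ is a submersion. The assertion about summands is the description of the graded piece obtained above.
\end{proof}

\subsection{Stokes subspaces of the blow-up}
The stack $D_\cX$ has a single wall, with $X_+=\cX'$, $X_-=\cX$ and $F=\cS\times B\mu_m$.

\begin{prop}\label{prop:admissible}
Suppose $\cX'$ has a chart as in Proposition \ref{prop:step}. Then on a nonempty open subset of the chart all Stokes subspaces are admissible, for some regular phase.
\end{prop}

\begin{proof}
Set $P=\xi=0$ and work near the origin, as in the previous proof. The eigenvalues near $0$ coincide by $(*)$. Their Stokes subspace $\sw K(\cX)_\C$ is admissible.

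The stack $F$ is a gerbe over its image in $Z$. Coherent sheaves on $F$ split orthogonally into isotypic parts, indexed by the monodromy orbits $O$ of irreducible representations of the relative stabilizer. The projections are FM operators, and each $K_k$ is a sum of such parts $K_O$.

For $\sigma_F\in H_Z(F)$ and $P=0$, only constant maps contribute to $L_F$, and they are unobstructed. So $L_F=\exp(-\sigma_F/z)$ for the Chen--Ruan product. The isotypic projections are the multiplications by the primitive idempotents $e_O$ of $H_Z^0(F)$, and each algebra $e_OH_Z(F)$ is local. Hence the connection of $F$ is a direct sum over $O$, and each summand has a single eigenvalue.

At the origin the nonzero eigenvalues $u_k$ lie on one circle centred at $0$. The solutions $\iota_kK_k$ have the fastest possible decay on the ray $\arg z=\arg u_k$. So they span $V^{\theta'}_{u_k}$ whenever $|\theta'-\arg u_k|<\pi/2$; in this range the ray from $u_k$ in direction $\theta'$ leaves the disc and meets no eigenvalue. By Proposition \ref{prop:asym}(2) and Lemma \ref{lem:recognition}, the graded piece at $u_k$ is, in a neighbourhood of the origin, the direct sum of the connections indexed by the $O$ with $K_O\subset K_k$.

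For each nonzero eigenvalue choose $k$ with $|\theta-\arg u_k|<\pi$, and rotate its phase from $\arg u_k$ to $\theta$. The ray from $u_k$ never meets $0$. When it meets another eigenvalue $u_l$, it leaves the disc there, so the Stokes subspace of $u_l$ is the admissible space $\iota_lK_{l,\C}$ for a suitable choice of $l$. By Lemma \ref{lem:mutation}(1), the graded piece is therefore carried onto $V^\theta_{u_k}$ by an isometric FM operator. At nearby points, and for nearby regular phases, the Stokes subspaces inside $V^\theta_{u_k}$ are the images of sums of the spaces $K_{O,\C}$. These are admissible by Section \ref{sec:FM}.
\end{proof}

\subsection{Crepant resolution correspondence}

\begin{thm}\label{thm:main}
The Main Theorem holds for every crepant pair over a base $Z$, with $H_Z^2$ in place of $H^2$. Moreover $f$ and $R$ are homogeneous, and $f$ preserves $H_Z$ at $P=0$.
\end{thm}

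\begin{proof}
We use induction on the largest order of a relative stabilizer, and then on the number of components of the locus where it occurs. If the order is one, then $\cX=Z=Y$. Each coefficient of the quantum product is then a finite sum of exponentials on $H^2(Z)$, and there is nothing more to prove. Otherwise the theorem holds for the pair $(\cX',Y')$ over $Z'$ of Proposition \ref{prop:geom}. We denote its data by $P'$, $f'$, $R'$, $\Phi'$.

\smallskip\noindent\emph{Step 1: a family of irregular connections.}
Curves of $Z'$ contracted in $Z$ have positive weight, by Proposition \ref{prop:geom}. So do the coordinates on $H_Z^{<2}$. Fix a monomial in $P$ and in the other formal variables. By homogeneity, its coefficient in the quantum products, in $f'^{\pm1}$ and in $R'^{\pm1}$ is a finite sum over these curve classes and is polynomial in these coordinates. We may therefore specialize $P'$ to $P$ and let the coordinates on $H_Z^{<2}$ take arbitrary complex values.

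The analytic variables now range over $H^2_{Z'}\oplus H_Z^{<2}$, which is $A(\cX')$ or $A(Y')$. At $P=0$ the map $f'$ preserves these spaces. Indeed, its components of negative weight vanish on them, and those of weight zero do not involve the variables of positive weight. It preserves $H_Z$ because it is determined by the Birkhoff factorization \eqref{eq:U}, which is equivariant for $\operatorname{Pic}Z$.

Thus $\cX'$ and $Y'$ have charts with $g=0$. Joining them by a neighbourhood of the path and by $f'$, we get a connected parameter space $\cB$. It carries a flat family of connections with solution space $V=K(\cX')_\C$, identified with $K(Y')_\C$ by $\Phi'$. Since $\Phi'$ preserves the line spanned by $[\mathcal O_p]$, equation \eqref{eq:point} shows that the eigenvalue $\tau^0$ is a well-defined function on $\cB$.

\smallskip\noindent\emph{Step 2: the two ends.}
Let $X$ be $\cX$ or $Y$, and extend its ample class $\omega$ to $D_X$. By Proposition \ref{prop:geom}(3), the linearizations $\omega+\nu c_1$ with $\nu\in\mathbb Q$ run through all the chambers. After adding to $\omega$ a sufficiently ample class from $Z$, they are ample on the quotients for all $\nu$ in the relevant bounded range. Start from the chart of $X'$ and apply Proposition \ref{prop:step} at each wall. We obtain a chart for $X$, in the direction $\omega$ up to a class from $Z$. Here $A(X)=H^0\oplus H_Z^2$ and $g\in H_Z^{>2}$. By $(*)$ we may remove $g$. This proves part (1).

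We also obtain a point $b_X\in\cB$ of which a point of $X$ is a summand, via a composition $j_X$ of the operators $\sw$. By \eqref{eq:point}, the single eigenvalue of $X$ is the eigenvalue $\tau^0$ of $\cB$. Its Stokes subspace at $b_X$ contains $j_XK(X)_\C$, and equals it by dimension. Let $\ft$ be the corresponding graded piece. By Lemma \ref{lem:recognition}, near $b_X$ we have
\begin{equation}\label{eq:ends}
\ft\circ j_X=\sG_X\,\fs_X(\sigma_X),
\end{equation}
with $\sG_X$ holomorphic and invertible at $z=0$. The map $\sigma_X(b,P,\xi)$ converges in $b\in\cB$, and takes values in $H_Z(X)$ at $P=\xi=0$. It is a submersion in $\xi$. Its component in $H^2_Z(X)$ is a submersion in $b$, since the chart provides a section.

By $(*)$, the eigenvalue $\tau^0$ has multiplicity $\dim H(X)$ throughout a neighbourhood of $b_X$. As $\cB$ is connected, its generic multiplicity is $\dim H(\cX)=\dim H(Y)$.

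\smallskip\noindent\emph{Step 3: the lattices.}
Move $b_\cX$ and $b_Y$ slightly, and join them by a path along which the number of distinct eigenvalues is maximal. By Proposition \ref{prop:admissible} and Lemma \ref{lem:mutation}(2), all Stokes subspaces along the path are admissible. Moreover, parallel transport of the graded piece $\ft$ is induced by an FM operator $\Pi$, which maps $j_\cX K(\cX)_\C$ isometrically onto $j_YK(Y)_\C$. Put
\[
\Phi=j_Y^\dagger\,\Pi\,j_\cX .
\]
This is an FM operator, and it is a bijective isometry over $\C$. Its inverse $\Phi^\dagger$ is an FM operator too, so $\Phi$ is an isomorphism of lattices. This proves part (3).

\smallskip\noindent\emph{Step 4: analytic continuation.}
Near $b_Y$, equation \eqref{eq:ends} says that
\[
\ft\,j_Y\,(z^{-\mu}z^{c_1}\Psi_Y)^{-1}=\sG_Y\,L_Y(\sigma_Y)
\]
is a Birkhoff factorization on a small circle in the $z$-plane. The left side continues along the path, up to holomorphic gauge transformations. It remains single-valued in $z$, since the monodromy of $\ft$ is constant. Its Birkhoff factorization exists off a proper analytic subset, and exists to all orders in $(P,\xi)$ wherever it exists at $P=\xi=0$. Perturb the path to avoid this subset. Then $L_Y(\sigma_Y)$ and $\sigma_Y$ continue along it. After a further perturbation, the two submersion properties of $\sigma_Y$ hold along the whole path.

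The dependence of $L_Y$ on $H^0$ is exponential, and that on $H_Z^{>2}$ is polynomial by $(*)$. These properties persist under continuation, as does the fact that $L_Y(\sigma_Y)$ factors through $\sigma_Y$. So $L_Y$, and with it the quantum product, continues along the projection of the path to $H^2(Y)$.

At the end of the path compare with \eqref{eq:ends} for $\cX$. Since $\Phi$ commutes with $c_1$, we obtain
\[
L_Y(\sigma_Y)\,\mathbb U=R\,L_\cX(\sigma_\cX),
\]
with $R$ holomorphic and invertible at $z=0$. This forces $\mathbb U$ to be single-valued, hence a Laurent polynomial in $z$. By $(*)$ and \eqref{eq:point}, $R^{\pm1}$ is polynomial in $z$. The right side is the Birkhoff factorization of the left side. So $\sigma_\cX=f(\sigma_Y)$, where $f$ is defined by factorizing $L_Y(\tau)\mathbb U$. This gives \eqref{eq:U} near a point $\tau_1\in H_Z(Y)$.

\smallskip\noindent\emph{Step 5: return to $H^2$.}
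By the string equation we may assume $\tau_1^0=0$, and then $f(\tau_1)^0=0$. Let $\tau_*$ and $\tau_*'$ be the components of $\tau_1$ and $f(\tau_1)$ in $H^2$. Since $\mathbb U$ is homogeneous, \eqref{eq:U} is preserved when all variables are scaled according to their weights. Under such scaling $(\tau_1,f(\tau_1))$ tends to $(\tau_*,\tau_*')$. Hence $L_Y(\tau_*)\mathbb U L_\cX(\tau'_*)^{-1}$ and its inverse are polynomial in $z$ at $P=\xi=0$.

So $L_Y(\tau)\mathbb U$ has a Birkhoff factorization for all $\tau$ near $\tau_*$, and this defines $f$ and $R$ there. Equation \eqref{eq:U} holds near the scaled points, hence near $\tau_*$ by the identity theorem. Uniqueness of the factorization makes $f$ and $R$ homogeneous, and makes $f$ preserve $H_Z$ at $P=0$. Finally, by \eqref{eq:flat}, $R|_{z=0}$ conjugates multiplication by $df(\alpha)$ to multiplication by $\alpha$. So $df$ is injective, and $f$ is invertible. This proves part (2).
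\end{proof}

\begin{cor}\label{cor:local}
Let $G\subset SL_n(\C)$ be finite and let $Y\to\C^n/G$ be a projective crepant resolution. The small quantum connections of $[\C^n/G]$ and $Y$ converge and are related by analytic continuation. The continuation identifies their $\widehat\Gamma$-integral structures by a Fourier--Mukai isomorphism from the representation ring of $G$ to $K(Y)$.
\end{cor}

\begin{proof}
Scaling lifts to $Y$, by the proof of Proposition \ref{prop:geom}. Multiply $[\C^n/G]$, $\C^n/G$ and $Y$ by $\C$, remove the preimages of the origin, and divide by $\C^*$. This gives a crepant pair which compactifies the given one. Apply Theorem \ref{thm:main} to it, with $P=\xi=0$.

Restriction to the open parts commutes with $\fs$, because only contracted curves contribute. It is surjective on cohomology, since the cohomology of the open parts is pure. The kernels of $\Phi$ and $\Phi^{-1}$ restrict to the open parts, where they define inverse isomorphisms. Hence the factorization \eqref{eq:U} descends to the quotients, and so do $f$ and $R$.
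\end{proof}

\section{Asymptotics of Mellin--Barnes integrals}\label{sec:MB}

This section proves Proposition \ref{prop:asym}.

We use the grade restriction theorem \cite{HL,BFK} in the following form. Fix a generic $k_0\in\mathbb R$. The \emph{window} consists of the complexes on $\fW$ whose weights on each component of $F$ lie in $(k_0-\eta/2,\,k_0+\eta/2)$. Restriction identifies the window with $D^b(X_-)$, and embeds it fully faithfully in $D^b(X_+)$. Next, pull a complex of weight $k$ back from $F$ to the locus attracted to $F$ along the positive weights, push it forward to $\fW$, and restrict to $X_+$. This functor is also fully faithful. The window and these functors, for $k$ in a suitable half-open interval of length $c$, give a semiorthogonal decomposition of $D^b(X_+)$.

Let $\sw$ and $\iota_k$ be the induced maps on topological $K$-theory. The kernel of $\sw$ is obtained by extending the diagonal to $X_-\times_Z\fW$ and correcting its weights by classes supported on the unstable locus. So $\sw$ is an FM operator, as is $\iota_k$. Both are isometric. The operator $\sw$ commutes with $\omega_0$, which has weight zero on $F$. Tensoring with $\Lambda^{r-1}$ shows that the rank of $K_k$ is periodic in $k$ with period $c$. So for any half-open interval $J$ of length $c$,
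\begin{equation}\label{eq:rank}
\dim H(X_+)=\dim H(X_-)+\sum_{F}\sum_{k\in J}\operatorname{rank}K_k ,
\end{equation}
where the first sum is over the components of $F$.

For a class $E$ on $\fW$ and $d\in\mathbb Z$, put
\[
\Pi_{\pm,d}=\mp\sqrt{2\pi z}\,\Res_{s=d}\varphi^\alpha_{X_\pm}(E)\,ds .
\]
By \eqref{eq:charge} and Proposition \ref{prop:fourier},
\[
\sum_d\Pi_{\pm,d}=\big(\Theta_\pm\alpha,\fs_\pm(E|_{X_\pm})(\sigma_\pm)\big).
\]
By Lemma \ref{lem:poles},
\begin{equation}\label{eq:residue}
\Pi_{+,d}-\Pi_{-,d}=\sqrt{2\pi z}\,\Res_{s=d}\varphi_F^\alpha(E)\,ds .
\end{equation}

Fix a monomial in $(Q,P,\tau)$ and take its coefficient. The prefactor in $f_{X_\pm}$ shows that $\Pi_{+,d}=0$ for $d\gg0$ and $\Pi_{-,d}=0$ for $d\ll0$. The coefficient of $\varphi_F^\alpha(E)$ is a finite sum of terms
\begin{equation}\label{eq:term}
z^{cs+e}(\log z)^l\,e^{2\pi iks}\,h(s)\prod_j\Gamma^{(l_j)}(a_j+w_js).
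\end{equation}
Here $h$ is rational, $k$ is a weight of $E|_F$, and $e,l,l_j$ are constants.

\smallskip\noindent\emph{Proof of (1).}
Take $k_0=-c\theta/2\pi$, and let $E$ be the window lift of $v$. Since $\sum|w_j|=c+2\eta$, Stirling's formula bounds \eqref{eq:term} on a vertical line by a power of $|s|$ times
\[
|z|^{c\operatorname{Re}s+e}\,|\log z|^l\exp\Big(|\operatorname{Im}s|\big(|c\arg z+2\pi k|-\pi\eta-\pi c/2\big)\Big).
\]
As $|k-k_0|<\eta/2$, this decays exponentially for $z$ in a wide sector centred at $\theta$. As $c>0$, the integrand decays faster than exponentially to the left, away from its poles. So the contour may be closed to the left. For large $d_0$, equation \eqref{eq:residue} gives
\[
\sum_d\Pi_{+,d}-\sum_{d\le d_0}\Pi_{-,d}=\frac{\sqrt{2\pi z}}{2\pi i}\int_{\operatorname{Re}s=d_0+1/2}\varphi^\alpha_F(E)\,ds=O(|z|^{cd_0-e'}),
\]
with $e'$ independent of $d_0$. This is the required expansion.

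\smallskip\noindent\emph{Proof of (2).}
Let $E$ be the class on $\fW$ which defines $\iota_kv$. It vanishes on $X_-$. On the given component of $F$ it is $v$ times the Koszul class of the negative part of the normal bundle. The reflection formula gives
\[
\gamma(s')(1-e^{-2\pi is'})=\frac{ie^{-\pi is'}}{\gamma(1-s')}.
\]
So the Koszul class moves the Gamma functions of negative weight to the denominator. For $s'=a+x/z$ and $\operatorname{Re}(x/z)\to-\infty$, the right side has the expansion \eqref{eq:stirling}, with $\log x=\log(-x)-\pi i$. The scalar phase of the integrand is therefore
\[
\phi(\lambda)=c\lambda\log\lambda-c\lambda+\lambda\Big(\sum_jw_j\log|w_j|+\pi i\eta+2\pi ik\Big).
\]
It has a critical point $\lambda_0$ with $\arg\lambda_0=-2\pi(k+\eta/2)/c$ and with modulus independent of $k$. The critical value is $-u_k$, where $u_k=c\lambda_0$.

Let $\arg z=\arg\lambda_0$, so that $\lambda_0/z>0$. For small $z$ all poles lie to the left of $\lambda_0/z$. By \eqref{eq:residue},
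\[
\sum_d\Pi_{+,d}=\frac{\sqrt{2\pi z}}{2\pi i}\int_{\operatorname{Re}s=\lambda_0/z}\varphi_F^\alpha(E)\,ds .
\]
On this line Stirling's series holds uniformly. The modulus of $e^{\phi/z}$ has its only maximum at the critical point, and decays like $e^{-\pi c|\operatorname{Im}s|/2}$. By Laplace's method, the integral is asymptotic to its stationary phase expansion. By Lemma \ref{lem:cone} and \eqref{eq:charge}, that expansion is $(\Theta_F\alpha,\fs_F(v)(\sigma_F))$. Substituting the number $\lambda_0$ is legitimate, since by homogeneity only finitely many powers of $\lambda_0$ accompany each power of $z$.

At the origin $M_W$ is the identity. So $\sigma_F$ is $u_k$ plus an untwisted class of positive degree. By localization, we can choose $\alpha$ restricting to a power of $\lambda$ times any given homogeneous class on one sector of $F$, and to zero on the other sectors. Then $\Theta_F\alpha|_{z=0}$ is a nonzero multiple of that class, plus classes of higher degree. Hence $\Theta_F|_{z=0}$ is surjective, simultaneously for all components of $F$.

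\smallskip\noindent\emph{Proof of (3).}
At the origin, the expansions in (1) and (2) are formal solutions of the equation in $z$ for $X_+$, with exponential factors $1$ and $e^{-u_k/z}$. Take those $k$ with $\arg u_k\in[0,2\pi)$. On each component of $F$ they form a half-open interval of length $c$ and give distinct $u_k$. The surjectivity of $\Theta_-$ and $\Theta_F$ makes these formal solutions linearly independent. By \eqref{eq:rank}, there are $\dim H(X_+)$ of them. So they account for all eigenvalues, and $0$ has multiplicity $\dim H(X_-)$. By (1), $\sw K(X_-)_\C\subset V_0^\theta$, and the dimensions agree. \qed

\appendix
\section{An analysis of Stokes subspaces}\label{app}

Consider the equations \eqref{eq:flat} along a holomorphic family with parameter $b$, with solution space $V$. A phase $\theta$ is \emph{regular} at $b_0$ if no difference of distinct eigenvalues is parallel to $e^{i\theta}$. For an eigenvalue $u$ at $b_0$, the \emph{Stokes subspace} $V^\theta_u$ consists of the $v$ such that, on a wide sector centred at $\theta$,
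\[
e^{u/z}\fs(v)=O(e^{\varepsilon/|z|})\qquad\text{for all }\varepsilon>0 .
\]

We use the following form of the theorems of Sibuya and Malgrange \cite{Si1,Si2}. Near $(b_0,0)$ there is a holomorphic system $z^2\partial_z\ft=A(b,z)\ft$, block diagonal according to the distinct eigenvalues at $b_0$, which is formally gauge equivalent to ours. For each regular $\theta$, the formal equivalence is the asymptotic expansion of a holomorphic one on a wide sector centred at $\theta$, uniformly for $b$ near $b_0$. Indeed, Sibuya's theorem gives the splitting on each sector. The Malgrange--Sibuya lemma, applied to the block diagonal parts of the transition matrices, makes the blocks single-valued.

The result applies to every truncation in $(P,\xi)$. The neighbourhood of $b_0$ does not depend on the truncation, because the higher coefficients solve linear equations with the same homogeneous part.

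It follows that $V=\bigoplus_uV_u^\theta$, and that $\dim V_u^\theta$ is the multiplicity of $u$. On $V_u^\theta$, the section $\fs$ is the image of a fundamental solution $\ft_u$ of the corresponding block. We call $\ft_u$ the \emph{graded piece}. It is unique up to holomorphic gauge transformations.

By flatness, this decomposition is independent of $b$ and $\xi$. At nearby points, $V_u^\theta$ is the sum of the Stokes subspaces of the eigenvalues near $u$. The decomposition is also independent of the Novikov variables. To see this, note that a projector $p$ satisfies $Q\partial_Qp=[\nu,p]$ with $\nu$ nilpotent, which forces a power series $p$ to be constant. The same argument applies to $P$.

\begin{lem}\label{lem:recognition}
Let $\fs'=L'z^{-\mu}z^{c_1}\Psi$ be the fundamental solution of a quantum connection, or of a graded direct summand of one, pulled back along a formal map in $(b-b_0,P,\xi)$. Let $j$ be an isomorphism from its solution space to $V_u^\theta$. Assume that $e^{u/z}\fs'$ is regular singular at $b_0$. Assume also that on some ray of the sector, $\fs\circ j\circ\fs'^{-1}$ has an asymptotic expansion in nonnegative powers of $z$, injective at $b=b_0$, $z=0$. Then $L'$ converges near $b_0$, and
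\[
\ft_u\circ j=\sG\,\fs',
\]
with $\sG$ holomorphic and invertible at $z=0$.
\end{lem}

\begin{proof}
Define $\sG$ by this equation, as a formal series in the parameters. By assumption it has an asymptotic expansion on a ray, which is an invertible formal gauge transformation. Modulo any power of the maximal ideal, the system satisfied by $e^{u/z}\fs'$ is an iterated extension of its restriction to $b_0$, so it is regular singular. The same then holds for $e^{u/z}\ft_u$. A formal gauge transformation between regular singular systems converges, and a nonzero solution of such a system cannot have zero expansion on a ray. So every Taylor coefficient of $\sG$ is holomorphic at $z=0$.

Thus $\ft_u\,j\,(z^{-\mu}z^{c_1}\Psi)^{-1}$ is single-valued in $z$ and holomorphic in $b$, and $\sG L'$ is its formal Birkhoff factorization. The factorization exists at $b_0$. It therefore exists holomorphically near $b_0$, to all orders in $(P,\xi)$. By uniqueness, $\sG$ and $L'$ are the Taylor series of its factors.
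\end{proof}

The next lemma is the usual mutation rule \cite{GGI,SS}. We include the proof because our blocks need not be regular singular.

\begin{lem}\label{lem:mutation}
Set $P=\xi=0$.
\begin{enumerate}
\item Let $\theta$ cross a value $\theta_0$ at a fixed point $b$. Let $U$ be the sum of the Stokes subspaces of the eigenvalues on the open ray $u+\mathbb R_{>0}e^{i\theta_0}$. Parallel transport of the graded piece at $u$ is the projection along $U$ onto one of the two orthogonals of $U$. It is isometric.
\item Suppose all Stokes subspaces are admissible at one regular pair $(b,\theta)$. Along any path on which the number of distinct eigenvalues is locally maximal, they stay admissible. Parallel transport of each graded piece is induced by an FM operator and is isometric.
\end{enumerate}
\end{lem}

\begin{proof}
Evaluate the constant pairing in \eqref{eq:flat} on the ray $\arg z=\theta+\pi/2$. This gives
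\begin{equation}\label{eq:semiorth}
\chi(V_u^\theta,V_{u'}^\theta)=0\qquad\text{if }\operatorname{Im}(ue^{-i\theta})<\operatorname{Im}(u'e^{-i\theta}).
\end{equation}
In particular $\chi$ is nondegenerate on each Stokes subspace.

Let $\theta_\pm$ be phases just above and below $\theta_0$. Their sectors overlap in almost a half-plane. On all of this overlap, $e^{-u'/z}$ is smaller than $e^{-u/z}$ exactly when $u'\in u+\mathbb R_{>0}e^{i\theta_0}$. So $U$ is the same for both phases, and $V_u^{\theta_+}$ and $V_u^{\theta_-}$ are identified modulo $U$. This identification is the transport of the graded piece. By \eqref{eq:semiorth},
\[
\chi(U,V_u^{\theta_+})=0=\chi(V_u^{\theta_-},U).
\]
Hence the transport is $1-p_U$ in one direction, and the other projection in the opposite direction. For $v,w\in V_u^{\theta_-}$ we have $\chi(v-p_Uv,\,w-p_Uw)=\chi(v,w)$. This proves (1).

For (2), subdivide the path into moves of two kinds. When $b$ varies and $\theta$ stays regular, the Stokes subspaces are constant. When $\theta$ crosses a value at fixed $b$, the space $U$ in (1) is a semiorthogonal sum of admissible subspaces, so it is admissible. The transport is then an FM operator, and its image is admissible by Section \ref{sec:FM}.
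\end{proof}

\begin{thebibliography}{99}
\bibitem{AO} M. Aganagic, A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021).
\bibitem{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).
\bibitem{BH} L. Borisov, R. P. Horja, \emph{Mellin--Barnes integrals as Fourier--Mukai transforms}, Adv. Math. 207 (2006).
\bibitem{BM} A. Brini, J. Ma, \emph{Integral and higher-genus quantum McKay correspondence in type D}, arXiv:2610.22359.
\bibitem{Br} J. Brown, \emph{Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. (2014).
\bibitem{BG} J. Bryan, T. Graber, \emph{The crepant resolution conjecture}, Proc. Sympos. Pure Math. 80 (2009).
\bibitem{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Computing genus-zero twisted Gromov--Witten invariants}, Duke Math. J. 147 (2009).
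\bibitem{CI} T. Coates, H. Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).
\bibitem{CIJ} T. Coates, H. Iritani, Y. Jiang, \emph{The crepant transformation conjecture for toric complete intersections}, Adv. Math. 329 (2018).
\bibitem{CIT} T. Coates, H. Iritani, H.-H. Tseng, \emph{Wall-crossings in toric Gromov--Witten theory I: crepant examples}, Geom. Topol. 13 (2009).
\bibitem{CR} T. Coates, Y. Ruan, \emph{Quantum cohomology and crepant resolutions: a conjecture}, Ann. Inst. Fourier 63 (2013).
\bibitem{FL} H. Fan, Y.-P. Lee, \emph{On Gromov--Witten theory of projective bundles}, Michigan Math. J. 69 (2020).
\bibitem{GGI} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem{GT} D. Genlik, H.-H. Tseng, \emph{Higher genus Gromov--Witten theory of $[\C^n/\mathbb Z_n]$ II: crepant resolution correspondence}, arXiv:2308.00780.
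\bibitem{Gi} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in: Frobenius manifolds, Vieweg, 2004.
\bibitem{Go} E. Gonz\'alez, \emph{Quantum Kirwan and shift operators}, arXiv:2612.20245.
\bibitem{GYY} Z. Gu, S. Yu, T. Y. Yu, \emph{Quantum cohomology of variations of GIT wall crossings}, preprint, 2025.
\bibitem{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem{HR} K. Hori, M. Romo, \emph{Exact results in two-dimensional $(2,2)$ supersymmetric gauge theories with boundary}, arXiv:1308.2438.
\bibitem{I1} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).
\bibitem{I2} H. Iritani, \emph{Ruan's conjecture and integral structures in quantum cohomology}, arXiv:0809.2749.
\bibitem{I3} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
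\bibitem{I4} H. Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne--Mumford stacks}, SIGMA 16 (2020).
\bibitem{I5} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem{IR} Y. Ito, M. Reid, \emph{The McKay correspondence for finite subgroups of $SL(3,\C)$}, in: Higher-dimensional complex varieties, de Gruyter, 1996.
\bibitem{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
\bibitem{PT} R. Pandharipande, H.-H. Tseng, \emph{The Hilb/Sym correspondence for $\C^2$: descendents and Fourier--Mukai}, Math. Ann. 375 (2019).
\bibitem{Ru} Y. Ruan, \emph{The cohomology ring of crepant resolutions of orbifolds}, Contemp. Math. 403 (2006).
\bibitem{SS} F. Sanda, Y. Shamoto, \emph{An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70 (2020).
\bibitem{ShSh} Y. Shen, M. Shoemaker, \emph{Quantum spectrum and Gamma structure for standard flips}, preprint, 2025.
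\bibitem{Si1} Y. Sibuya, \emph{Simplification of a system of linear ordinary differential equations about a singular point}, Funkcial. Ekvac. 4 (1962).
\bibitem{Si2} Y. Sibuya, \emph{Linear differential equations in the complex domain: problems of analytic continuation}, Amer. Math. Soc., 1990.
\bibitem{Th} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
\bibitem{TR} \emph{Topological recursion, crepant transformation conjecture, and holomorphic anomaly equations}, arXiv:2612.45979.
\bibitem{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).
\end{thebibliography}

\end{document}
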